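# Tight Resolution Bounds for Tseitin Formulas, via Percolation in Minimal Well-Linked Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the length of resolution refutations of Tseitin formulas. We show that for every connected graph of treewidth $k$, every refutation of its Tseitin formula has size $2^{\Omega(k)}$. To the best of our knowledge, this was previously known only for regular resolution and for special graphs. For general resolution, the best bound in terms of $k$ alone came from the Excluded Grid Theorem, which cannot give more than $2^{O(\sqrt k)}$. We also show that on Tseitin formulas, regular resolution polynomially simulates both resolution and Sums-of-Squares. Our main step is to prove that a minimal well-linked subcubic graph keeps a constant fraction of its treewidth when a constant fraction of its edges is deleted at random. The argument also answers a 1996 question of Benjamini and Schramm: bond percolation has $p_c<1$ on every graph of isoperimetric dimension greater than $1$.

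## 1 Introduction

We study Tseitin formulas [Tse68], one of the oldest families of hard instances in proof complexity. Let $G$ be a connected graph with at least one edge, and let $\chi:V(G)\to\mathbb F_2$ have odd sum. Every edge $e$ has a variable $x_e$, and every vertex $v$ has an equation $\sum_{e\ni v}x_e=\chi(v)$, written as $2^{\deg(v)-1}$ clauses. The resulting formula $\mathrm{Ts}(G)$ is unsatisfiable, since its equations add up to $0=1$.

A *resolution refutation* derives the empty clause from the formula, using the rule that infers $C\vee C'$ from $C\vee x$ and $C'\vee\bar x$. Its *size* is its number of clauses. It is *regular* if no variable is resolved twice along a path of the derivation.

Urquhart [Urq87] proved an exponential lower bound when $G$ is an expander. Dantchev and Riis [DR01] proved a bound of $2^{\Omega(g)}$ for the $(g\times g)$-grid, and Alekhnovich and Razborov [AR11] obtained tight bounds for graphs that are suitably covered by short cycles. These results suggest that the right bound is $2^{\Omega(k)}$, where $k=\mathrm{tw}(G)$.

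For *regular* resolution this is known. Itsykson et al. [IRSS21] proved a bound of $2^{\Omega(k/\log n)}$ for $n$-vertex graphs. De Colnet and Mengel [dCM21] removed the logarithm for bounded degree, and Itsykson, Riazanov and Smirnov [IRS22] did so for all graphs.

For general resolution the problem has remained open. In bounded degree, refutations need clauses with $\Omega(k)$ literals [AR11, GTT20], but the size–width relation [BW01] turns this into a size bound of only $2^{\Omega(k^2/n)}$. Bounds independent of $n$ are obtained by passing to a grid minor, as in [GIRS19]. With the exponents $9$ of Chuzhoy and Tan [CT21] and $6$ of Hajiaghayi [Haj26], this gives roughly $2^{k^{1/9}}$ and $2^{k^{1/6}}$ respectively. In this paper we prove the optimal bound.

**Theorem 1.1** *There is a constant $c>0$, such that for every connected graph $G$, every resolution refutation of $\mathrm{Ts}(G)$ has size at least $2^{c\cdot \mathrm{tw}(G)}$.*

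When the degrees are unbounded, the exact parameter is the treewidth of the line graph $L(G)$. Our bound for it also holds for the much stronger Sums-of-Squares (SoS) system, defined in Section 2.

**Theorem 1.2** *There is a constant $c>0$ with the following property. Let $G$ be connected, let $w=\mathrm{tw}(L(G))$, and let $N$ be the number of clauses of $\mathrm{Ts}(G)$. If $\mathrm{Ts}(G)$ has a resolution or SoS refutation of size $s$, then $s+N\ge 2^{cw}$.*

A regular refutation of $\mathrm{Ts}(G)$ can be constructed in time $2^{O(w)}\mathrm{poly}(N)$ [AR11]. By Theorem 1.2, this time is polynomial in $s+N$. So on Tseitin formulas, regular resolution polynomially simulates both systems, and a refutation can be found in time polynomial in the sizes of the formula and of its shortest refutation.

Our proof has a consequence for percolation. For an infinite graph $G$, let $p_c(G)$ be the infimum of the values $p$ for which keeping every edge independently with probability $p$ leaves an infinite component with positive probability. The graph has *isoperimetric dimension greater than $1$* if, for some $\lambda,\epsilon>0$, every finite vertex set $U$ has at least $\lambda|U|^\epsilon$ outgoing edges.

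Benjamini and Schramm [BS96] asked whether this condition implies $p_c<1$. Kozma [Koz07] and Teixeira [Tei16] answered the question under additional geometric assumptions. Duminil-Copin et al. [DGRSY20] answered it for bounded degree and dimension greater than $4$, and Easo, Severo and Tassion [EST25] for dimension greater than $2$.

**Theorem 1.3** *Every infinite, connected, locally finite graph of isoperimetric dimension greater than $1$ has $p_c<1$.*

These results have two limitations. The constants we obtain are very small. Also, Theorem 1.3 concerns bond percolation. The site version follows for bounded degree [GS98], but we do not prove it for unbounded degree.

We now outline the proof. As in [BP96, DR01], we assign random values to a random set of edges, so that all wide clauses of a short refutation become satisfied. For a tight bound, we must assign a constant fraction of the edges while losing only a constant factor in treewidth. This fails in an arbitrary graph, whose connectivity may pass through long narrow corridors.

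We overcome this with the idea behind the constant-loss splitting of clusters in Chuzhoy's proof of the Excluded Grid Theorem [Chu16]. She passes to a *minimal* subgraph in which a set of terminals is well-linked. She then controls its clusters by showing that a bad cluster would contain a deletable edge, building on a lemma of Chekuri, Khanna and Shepherd [CKS04].

We use the same scheme to split the graph into a random part and a part of large treewidth, without constructing a grid. Our deletable edge lemma shows that in the minimal graph, the size of every terminal-free cluster is polynomial in the size of its boundary. Its proof uses the linear-algebraic method of Kratsch and Wahlström [KW20]. The sparsifiers of [CC15] also have polynomial size, but they lose a polylogarithmic factor in treewidth.

The minimal graph is thus a finite analogue of a graph of isoperimetric dimension greater than $1$. We show that such a graph has only $2^{O(b)}$ minimal cutsets of size $b$, and a union bound then controls the random deletion. For uniformly transient graphs, such a count was proved in [EST25] using random walks. We instead encode a cutset by the mistakes of an algorithm that predicts the side of each vertex. The predictor is the minimum-energy interpolation of Herbster and Lever [HL09]. We use a Caccioppoli-type inequality to make the number of its mistakes linear in $b$.

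**Organization.** Section 2 contains preliminaries. Section 3 states the main structural theorem and derives Theorems 1.1 and 1.2 from it. Section 4 proves the structural theorem. The count of cutsets that it needs is established in Section 5, together with Theorem 1.3.

## 2 Preliminaries

Graphs may have parallel edges but no loops, and they are finite except in Theorem 1.3. A graph is *subcubic* if all its degrees are at most $3$. A graph $H$ is a *topological minor* of $G$ if $G$ contains a subdivision of $H$.

For a vertex set $S$, let $\mathrm{out}(S)$ be the set of edges leaving $S$, and let $d(S)=|\mathrm{out}(S)|$. For all vertex sets $S,R$,
$$d(S)+d(R)=d(S\cap R)+d(S\cup R)+2|E(S\setminus R,R\setminus S)|.\tag{1}$$

For disjoint vertex sets $A,B$, an *$A$–$B$ cutset* is a set of edges meeting every path from $A$ to $B$. It is *minimal* if no proper subset of it is an $A$–$B$ cutset. A minimal cutset $X$ equals $\mathrm{out}(S)$, where $S$ is the set of vertices reachable from $A$ in $G\setminus X$.

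### 2.1 Well-Linkedness and Linkages

We allow several terminals to share a vertex.

**Definition 2.1** Let $0<\alpha\le1$. A weighting $\pi:V(G)\to\mathbb Z_{\ge0}$ of total weight $k$ is *$\alpha$-well-linked* if $\pi(v)\le k/2$ for every vertex $v$, and $d(S)\ge\alpha\min\{\pi(S),k-\pi(S)\}$ for every $S\subseteq V(G)$. The vertices of positive weight are called *terminals*.

In a subcubic graph, such a weighting has $\pi(v)\le3/\alpha$ for all $v$.

A vertex set is *node-well-linked* if every two disjoint subsets of it of the same size $j$ are joined by $j$ node-disjoint paths. If the set has at least two vertices, its indicator function is $1$-well-linked.

**Lemma 2.1** ([Ree97]; see [Chu16, Section 2]) *A graph of treewidth $k$ has a node-well-linked set of size $\Omega(k)$.*

We also use the representability of gammoids.

**Lemma 2.2** ([Mas72]; see [KW20]) *Let $B$ be a set of $b$ nodes of a graph. The nodes of the graph can be assigned vectors in $\mathbb R^b$, so that the rank of every node set $Z$ equals the maximum number of node-disjoint paths from $Z$ to $B$.*

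### 2.2 Refutations and Degree Reduction

A *monomial* is a product of literals, viewed as a real function on the Boolean cube. For a clause $C$, let $M_C$ be the monomial that equals $1$ exactly when $C$ is false. An *SoS refutation* is an identity
$$\sum_i f_i^2+\sum_C g_CM_C=-1$$
on the cube, where $C$ ranges over the clauses of the formula and $f_i,g_C$ are real combinations of monomials. Its *size* is the total number of monomials in the $f_i$ and $g_C$. Its *degree* is the largest degree of a summand.

**Theorem 2.3** ([Gri01, Sch08]) *Consider a system of equations over $\mathbb F_2$ with at most three variables each. Suppose that every derivation of $0=1$ by repeated addition of two equations contains an equation with at least $t$ variables. Then every SoS refutation of the corresponding clauses has degree $\Omega(t)$.*

In both proof systems, substituting constants or literals for variables turns a refutation into a refutation of the substituted formula, of no larger size. The next two statements are routine, and we prove them in the Appendix.

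**Observation 2.4** *Let $G$ be connected.*

1. *For every vertex $v$, some assignment violates the equation of $v$ and no other. Different choices of $\chi$ give the same formula up to negating variables.*
2. *Let $G'$ be a connected subgraph containing $v$. Fixing all edges outside $G'$ according to such an assignment turns $\mathrm{Ts}(G)$ into $\mathrm{Ts}(G')$.*
3. *If $H$ is a connected topological minor of $G$, then a refutation of $\mathrm{Ts}(G)$ yields a refutation of $\mathrm{Ts}(H)$ of no larger size.*

**Lemma 2.5** *There is a constant $\alpha_0>0$, such that for every connected graph $G$ of maximum degree $\Delta$ there are connected subcubic graphs $G_1,G_2$ with the following properties.*

1. *We have $\mathrm{tw}(G_1)\ge\mathrm{tw}(G)$. A resolution refutation of $\mathrm{Ts}(G)$ of size $s$ yields one of $\mathrm{Ts}(G_1)$ of size at most $2s^2$.*
2. *If $w=\mathrm{tw}(L(G))$ exceeds a suitable constant, then $G_2$ has an $\alpha_0$-well-linked weighting of total weight $\Omega(w)$. A resolution or SoS refutation of $\mathrm{Ts}(G)$ of size $s$ yields one of $\mathrm{Ts}(G_2)$ of size $2^{O(\Delta)}s$.*

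## 3 Proving the Lower Bounds

Both lower bounds rest on the following theorem, which is proved in Section 4.

**Theorem 3.1** *For every $0<\alpha\le1$ there is $0<q<1$ such that the following holds. Let $G$ be a connected subcubic graph with an $\alpha$-well-linked weighting of total weight $k\ge100/\alpha$. Then $G$ has a $3$-edge-connected cubic topological minor $H$, with an $\alpha$-well-linked weighting $\pi$ of total weight $k$, that has the following property. If $D$ contains every edge of $H$ independently with probability $q$, then with probability at least $1-2^{1-k}$,*
$$|\mathrm{out}_H(S)\setminus D|\ge\alpha k/16\quad\text{for all $S$ with }k/8\le\pi(S)\le7k/8.\tag{2}$$

**Corollary 3.2** *For every $0<\alpha\le 1$ there are $c,k_0>0$ such that the following holds. If $G$ is as in Theorem 3.1 and $k\ge k_0$, then every resolution or SoS refutation of $\mathrm{Ts}(G)$ has size at least $2^{ck}$.*

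**Proof:** By Observation 2.4, it suffices to consider $\mathrm{Ts}(H)$. Let $0<\eta\le\alpha/16$ be a sufficiently small constant depending on $\alpha$. Suppose that $\mathrm{Ts}(H)$ has a refutation of size less than $\frac12e^{q\eta k/6}$.

For resolution, let $\mathcal F$ be the set of its clauses. For SoS, let $\mathcal F$ be the set of clauses $C$ such that $M_C$ is one of the monomials counted in its size. Call a clause *wide* if it has at least $\eta k$ variables.

*Step 1: the restriction.* Choose $D$ as in Theorem 3.1, and let $H^*$ be a component of $H\setminus D$ of maximum weight. Let $\xi_D$ be an assignment, determined by $D$, that violates only one equation, belonging to a vertex of $H^*$. Independently of $D$, choose a uniformly random element $z$ of the cycle space of $H$.

The assignment $\xi=\xi_D+z$ violates the same single equation. Fix all edges outside $H^*$, including all of $D$, according to $\xi$. This turns the formula into $\mathrm{Ts}(H^*)$.

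Let $F$ be the set of edges in a wide clause $C$. We claim that some $F'\subseteq F$ with $|F'|\ge|F|/3$ leaves $H\setminus F'$ connected. This is clear if $H\setminus F$ is connected. If it has $j\ge2$ components, then $|F|\ge3j/2$ by $3$-edge-connectivity, and restoring $j-1$ edges reconnects it.

The set $F'$ avoids a spanning tree, and every assignment to the non-tree edges extends uniquely to an element of the cycle space. So, conditioned on $D$, the values of $\xi$ on $F'$ are uniform and independent. Therefore the restriction fails to satisfy $C$ with probability at most
$$\mathbf E\big[2^{-|F'\cap D|}\big]=(1-q/2)^{|F'|}\le e^{-q\eta k/6}.$$

By the union bound, there is an outcome in which (2) holds and every wide clause of $\mathcal F$ is satisfied. Fix this outcome. We obtain either a resolution refutation of $\mathrm{Ts}(H^*)$ with no wide clause, or an SoS refutation of it of degree at most $2\eta k+3$.

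By (2), no union of components of $H\setminus D$ has weight in $[k/8,7k/8]$. So the components cannot all have weight below $k/8$, and hence $\pi(V(H^*))>7k/8$. Recall also that every vertex has weight at most $3/\alpha<k/8$.

*Step 2: resolution.* We follow [BW01]. For a clause $C$, let $\mu(C)$ be the least weight of a set $S\subseteq V(H^*)$ whose equations imply $C$. Clauses of the formula have $\mu<k/8$. The empty clause has $\mu>7k/8$, since every proper subset of the equations is satisfiable. Since $\mu$ is subadditive under resolution steps, some clause $C$ of the refutation has $k/8\le\mu(C)<k/4$.

Let $S$ be an inclusion-minimal set attaining $\mu(C)$. Let $e$ be an edge of $H^*$ leaving $S$, with endpoint $v\in S$. Some assignment satisfies the equations of $S\setminus\{v\}$ and falsifies $C$, so it violates the equation of $v$. After flipping $x_e$, it satisfies all equations of $S$, and hence also $C$. Thus $x_e$ occurs in $C$. By (2), $C$ has at least $\alpha k/16$ variables, so it is wide, a contradiction.

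*Step 3: Sums-of-Squares.* Every equation derived by additions is the sum of the equations of some set $S\subseteq V(H^*)$, and its variables are the edges of $H^*$ leaving $S$. Addition corresponds to symmetric difference, and $0=1$ corresponds to $S=V(H^*)$.

The first set of weight at least $k/8$ in a derivation of $0=1$ has weight below $k/4$. By (2), its equation has at least $\alpha k/16$ variables. Theorem 2.3 now gives degree $\Omega(\alpha k)$, a contradiction when $\eta$ is small and $k$ is large. $\square$

We can now prove the first two theorems. In both, we may assume that the treewidth exceeds a large constant, since $s\ge2$ in the first and $s+N\ge2$ in the second.

For Theorem 1.1, apply Lemma 2.1 and Corollary 3.2 to $G_1$, with $\alpha=1$. This gives $2s^2\ge2^{\Omega(\mathrm{tw}(G))}$.

For Theorem 1.2, apply Corollary 3.2 to $G_2$. This gives $2^{O(\Delta)}s\ge2^{\Omega(w)}$. Since $N\ge2^{\Delta-1}$, the left-hand side is $(s+N)^{O(1)}$.

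## 4 Constructing a Robust Subgraph

This section proves Theorem 3.1. Among all connected topological minors of $G$ that have an $\alpha$-well-linked weighting of total weight $k$, let $H$ be one with the fewest edges. Let $\pi$ be such a weighting of $H$, and let $T$ be its set of terminals. Then $2<\alpha k/3\le|T|\le k$.

### 4.1 The Minimal Graph

**Claim 4.1** *The graph $H$ is $3$-edge-connected, and hence cubic and simple.*

**Proof:** Otherwise a minimum cut of $H$ has at most two edges. Both of its sides are connected. Let $S$ be a side with $\pi(S)\le k/2$, so that $\pi(S)\le2/\alpha$. Let $u\notin S$ be an endpoint of a cut edge. Contract $S\cup\{u\}$ into one vertex, add up the weights, and delete loops.

The new graph is $H\setminus S$, with an extra edge $(u,u')$ if a second cut edge has outer endpoint $u'\ne u$. This edge can be routed through $S$. So the new graph is a connected topological minor of $H$ with fewer edges. Each of its cuts is a cut of $H$, and the new vertex has weight at most $5/\alpha\le k/2$. This contradicts the choice of $H$.

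Finally, two vertices joined by parallel edges would form a proper subset with at most two outgoing edges. $\square$

Call a set $R\subseteq V(H)$ *tight* if $d(R)\le d(R')$ whenever $R'\cap T=R\cap T$. The complement of a tight set is tight.

**Claim 4.2** *Every edge of $H$ leaves some tight set.*

**Proof:** For every edge $e$, the graph $H\setminus\{e\}$ is connected, so $\pi$ is not $\alpha$-well-linked in it. Thus some set $R$ with $e\in\mathrm{out}(R)$ has $d(R)-1<\alpha\min\{\pi(R),k-\pi(R)\}$. Every set $R'$ with the same terminals then has $d(R')>d(R)-1$. $\square$

If $R$ is tight and $S$ contains no terminals, then $d(S\cup R)\ge d(R)$. So (1) gives
$$d(S\cap R)+2|E(S\setminus R,R\setminus S)|\le d(S).\tag{3}$$

### 4.2 A Deletable Edge Lemma

The next lemma shows that a large cluster with a small boundary would contain an edge that lies in no tight cut.

**Lemma 4.3** *Every set $U\subseteq V(H)\setminus T$ has $|U|\le2\,d(U)^6$.*

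**Proof:** Let $b=d(U)$. For $Z\subseteq U$, define
$$\rho(Z)=\min\{d(S)\mid Z\subseteq S\subseteq U\}.$$
A set $S$ attaining the minimum is a *minimizer* for $Z$. By (1), the union of two minimizers for $Z$ is again a minimizer. Let $U'$ be the set of vertices of $U$ whose three neighbors all lie in $U$. Then $|U|\le|U'|+b$.

**Claim 4.4** *For every $v\in U'$, the set $U\setminus\{v\}$ is a union of six sets $Z$, each with $\rho(Z\cup\{v\})>\rho(Z)$.*

We first complete the proof of the lemma using the claim. Apply Lemma 2.2 to the line graph of $H$, with $B=\mathrm{out}(U)$. For $v\in U$, let $W_v\subseteq\mathbb R^b$ be the span of the vectors of the three edges at $v$. Let $W(Z)=\sum_{v\in Z}W_v$. By Menger's theorem, $\dim W(Z)$ is the least number of edges separating $Z$ from $V(H)\setminus U$, which is $\rho(Z)$.

Fix $v\in U'$, with its six sets $Z_1,\dots,Z_6$. None of the spaces $W(Z_i)$ contains $W_v$, so some $y_v\in W_v$ lies outside all of them. For each $i$, choose a linear form that vanishes on $W(Z_i)$ but not at $y_v$. Let $P_v$ be the product of these six forms.

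Then $P_v(y_v)\ne0$, and $P_v(y_u)=0$ for every other $u\in U'$. So the $P_v$ are linearly independent homogeneous polynomials of degree $6$ in $b$ variables. Hence $|U'|\le b^6$. $\square$

**Proof of Claim 4.4:** Let $u_1,u_2,u_3$ be the neighbors of $v$. By Claim 4.2, there are tight sets $R_i$ with $u_i\in R_i$ and $v\notin R_i$. For $i<j$, let
$$Z_{ij}=U\cap R_i\cap R_j,\qquad Z'_{ij}=U\setminus(R_i\cup R_j\cup\{v\}).$$
Every vertex lies inside two of the sets $R_i$ or outside two of them. So the union of these six sets is $U\setminus\{v\}$.

Suppose that $\rho(Z_{ij}\cup\{v\})=\rho(Z_{ij})$. Then some minimizer $S$ for $Z_{ij}$ contains $v$. By (3), $S\cap R_i$ is also a minimizer, and no edge joins $S\setminus R_i$ to $R_i\setminus S$. Since $v\in S\setminus R_i$, it follows that $u_i\in S\cap R_i$. The same holds for $j$.

So $(S\cap R_i)\cup(S\cap R_j)$ is a minimizer that contains $u_i$ and $u_j$ but not $v$. Adding $v$ to it decreases its boundary, a contradiction.

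Now let $Z=Z'_{ij}$, and let $Z\cup\{v\}\subseteq S\subseteq U$. Intersecting $S$ with the complements of $R_i$ and $R_j$ gives $Z\cup\{v\}$. Applying (3) twice, we get $d(S)\ge d(Z\cup\{v\})$. At most one neighbor of $v$ lies in $Z$, so $d(Z\cup\{v\})>d(Z)\ge\rho(Z)$. Hence $\rho(Z\cup\{v\})>\rho(Z)$. $\square$

### 4.3 Deleting Random Edges

The last ingredient is the following theorem, whose proof is deferred to Section 5.

**Theorem 4.5** *For all $0<\lambda,\epsilon\le1$ there is $K\ge1$ such that the following holds. Let $A_0,B_0$ be disjoint vertex sets in a finite graph. Suppose that $d(U)\ge\lambda|U|^\epsilon$ for every set $U$ disjoint from $A_0\cup B_0$. Then for every $b$, there are at most $K^b$ minimal $A_0$–$B_0$ cutsets of size $b$.*

By Lemma 4.3, the theorem applies to $H$ and every partition $(A_0,B_0)$ of $T$, with $\lambda=1/2$ and $\epsilon=1/6$. Define $q$ by $2K\sqrt q=2^{-16/\alpha}$.

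Consider the at most $2^k$ partitions of $T$ in which both parts have weight at least $k/8$. By well-linkedness, a minimal cutset for such a partition has size $b\ge\alpha k/8$. At least half of its edges lie in $D$ with probability at most $2^bq^{b/2}$. The probability that this happens to any of these cutsets is therefore at most
$$2^k\sum_{b\ge\alpha k/8}(2K\sqrt q)^b\le2^k\cdot2\cdot2^{-2k}=2^{1-k}.$$

Suppose that it happens to none of them. For every set $S$ as in (2), $\mathrm{out}(S)$ contains a minimal $(S\cap T)$–$(T\setminus S)$ cutset. At least $\alpha k/16$ edges of this cutset lie outside $D$. This proves Theorem 3.1.

## 5 Counting Minimal Cutsets

Before proving Theorem 4.5, we deduce Theorem 1.3 from it.

**Proof of Theorem 1.3:** We may assume that $\lambda,\epsilon\le1$. Delete every edge independently with probability $1/(3K)$.

Fix a vertex $o$ and a ball around it, and contract all vertices outside the ball into one vertex $o'$. Theorem 4.5 applies to this finite graph, with $A_0=\{o\}$ and $B_0=\{o'\}$. If no remaining path from $o$ leaves the ball, then some minimal cutset has been deleted entirely. This has probability at most $\sum_{b\ge1}3^{-b}=1/2$.

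Letting the radius grow, we see that $o$ lies in an infinite component with probability at least $1/2$. $\square$

We now turn to Theorem 4.5. Let $V$ be the vertex set, let $T=A_0\cup B_0$, and let $r=1+\epsilon/2$. Orient the edges arbitrarily. For $f:V\to\mathbb R$ and $e=(u,v)$, write $\nabla_ef=f(u)-f(v)$. The *energy* of $f$ is
$$\mathcal E(f)=\sum_e|\nabla_ef|^r.$$

### 5.1 Two Energy Inequalities

The first inequality is a standard consequence of isoperimetry.

**Lemma 5.1** *There is $\kappa=\kappa(\lambda,\epsilon)>0$, such that every $h\ge0$ that vanishes on $T$ has $\mathcal E(h)\ge\kappa(\max h)^r$.*

**Proof:** Order $V\setminus T$ as $v_1,\dots,v_n$, so that the values $h_i=h(v_i)$ are non-increasing. Set $h_i=0$ for $i>n$. Fix $j\ge0$, and let $b_j=\lceil\lambda2^{j\epsilon}\rceil$ and $\delta_j=h_{2^j}-h_{2^{j+1}}$.

For every $i\le n$ with $2^j\le i<2^{j+1}$, select $b_j$ edges leaving $\{v_1,\dots,v_i\}$. Let $E_j$ be the set of all selected edges, so $|E_j|\le2^jb_j$. For each edge $e$, the value $|\nabla_eh|$ is at least the sum of $h_i-h_{i+1}$ over the indices $i$ that selected $e$. By Hölder's inequality,
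$$b_j\delta_j\le\sum_{e\in E_j}|\nabla_eh|\le(2^jb_j)^{1-1/r}\mathcal E(h)^{1/r}.$$

Hence $\delta_j^r\le2^{j(r-1)}\mathcal E(h)/b_j\le2^{-j\epsilon/2}\mathcal E(h)/\lambda$. Since $\max h=\sum_j\delta_j$, we can take $\kappa=\lambda(1-2^{-\epsilon/(2r)})^r$. $\square$

For disjoint sets $A\supseteq A_0$ and $B\supseteq B_0$, fix a function $\theta_{A,B}$ of minimum energy among those equal to $1$ on $A$ and to $0$ on $B$. Truncation does not increase energy, so we may take its values in $[0,1]$.

The next lemma says that a substantial change to this function costs a fixed amount of energy, however large its own energy is.

**Lemma 5.2** *Let $\theta=\theta_{A,B}$. Suppose that $f:V\to[0,1]$ agrees with $\theta$ on $A\cup B$, and differs from it by at least $1/2$ at some vertex. Then $\mathcal E(f)\ge\mathcal E(\theta)+\gamma$, where $\gamma=(r-1)\kappa/960$.*

**Proof:** Let $h=f-\theta$. For $e=(u,v)$, define
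$$\sigma_e=|\nabla_e\theta|,\qquad\tau_e=|\nabla_eh|,\qquad m_e=\sqrt{\tfrac12\big(h(u)^2+h(v)^2\big)}.$$
Then $m_e\le1$ and $|\nabla_e(h^2)|\le2m_e\tau_e$. Let
$$J=\sum_{e:\,\tau_e>0}\tau_e^2(\sigma_e+\tau_e)^{r-2},\qquad Q=\sum_em_e^2\sigma_e^r.$$

Since $\theta$ minimizes the energy, every $\varphi$ that vanishes on $A\cup B$ satisfies
$$\sum_e\mathrm{sign}(\nabla_e\theta)\,\sigma_e^{r-1}\,\nabla_e\varphi=0.\tag{4}$$

The function $|t|^r$ has an absolutely continuous derivative. For $\tau_e>0$, its second derivative is at least $r(r-1)(\sigma_e+\tau_e)^{r-2}$ whenever $0<|t|\le\sigma_e+\tau_e$. Expand $|\nabla_ef|^r$ around $\nabla_e\theta$ and sum over the edges. The linear terms cancel by (4) with $\varphi=h$, and so
$$\mathcal E(f)-\mathcal E(\theta)\ge\tfrac{r-1}{2}J.\tag{5}$$

It remains to bound $J$ from below. Call an edge *flat* if $4\tau_e\le m_e\sigma_e$. Every other edge has $\tau_e>0$ and $m_e(\sigma_e+\tau_e)\le5\tau_e$, and therefore
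$$m_e\tau_e(\sigma_e+\tau_e)^{r-1}\le5\tau_e^2(\sigma_e+\tau_e)^{r-2}.\tag{6}$$

Apply (4) with $\varphi=h^2\theta$. We have $\nabla_e\varphi=m_e^2\nabla_e\theta+\frac12(\theta(u)+\theta(v))\nabla_e(h^2)$ and $0\le\theta\le1$. It follows that
$$Q\le2\sum_em_e\tau_e\sigma_e^{r-1}.$$
Flat edges contribute at most $Q/2$ to the right-hand side. By (6), the other edges contribute at most $10J$. Hence $Q\le20J$.

Next, $\mathcal E(h^2)\le\sum_e(2m_e\tau_e)^r$. A flat edge contributes at most $(m_e^2\sigma_e/2)^r\le m_e^2\sigma_e^r/2$ to this sum. Any other edge contributes at most $4m_e\tau_e^r$, which by (6) is at most $20\tau_e^2(\sigma_e+\tau_e)^{r-2}$. Thus
$$\mathcal E(h^2)\le Q/2+20J\le30J.$$

Finally, $h^2$ vanishes on $T$ and has maximum at least $1/4$. By Lemma 5.1, $\mathcal E(h^2)\ge\kappa/16$. So $J\ge\kappa/480$, and (5) completes the proof. $\square$

### 5.2 Encoding a Cutset

Let $X=\mathrm{out}(S)$ be a minimal $A_0$–$B_0$ cutset of size $b$, where $S$ is the set of vertices reachable from $A_0$ after deleting $X$. We describe a procedure that recovers $X$ by asking questions with three possible answers.

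The procedure maintains sets $A\subseteq S$, $B\subseteq V\setminus S$ and $Y\subseteq X$. It starts from $(A_0,B_0,\emptyset)$ and runs as long as $Y$ is not an $A_0$–$B_0$ cutset.

In each iteration, let $\theta=\theta_{A,B}$. Some path from $A_0$ to $B_0$ avoids $Y$, and $\theta$ goes from $1$ to $0$ along it. So some edge $e\notin Y$ has endpoints $u,v$ with $\theta(u)>1/2\ge\theta(v)$. Take the first such edge in a fixed ordering, and ask which of the following cases holds.

1. If $u\notin S$, add $u$ to $B$.
2. If $u,v\in S$, add $v$ to $A$.
3. If $u\in S$ and $v\notin S$, add $e$ to $Y$.

Each case preserves the three containments. The third case occurs at most $b$ times.

In the first two cases, the new function $\theta_{A,B}$ agrees with the old one on the old set $A\cup B$. It differs from the old one by at least $1/2$ at the added vertex. By Lemma 5.2, its energy is larger by at least $\gamma$. On the other hand, the indicator function of $S$ is always a candidate for $\theta_{A,B}$, so the energy never exceeds $b$. These two cases therefore occur at most $b/\gamma$ times in total.

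When the procedure stops, $Y\subseteq X$ is a cutset, so $Y=X$ by minimality. Every step is determined by the previous answers. Distinct cutsets of size $b$ thus correspond to distinct leaves of a ternary tree of depth at most $(1+1/\gamma)b$. This proves Theorem 4.5, with $K=3^{1+1/\gamma}$.

## A Proofs Omitted from Section 2

### A.1 Proof of Observation 2.4

Flipping the variables along a path changes the parity at its two endpoints and nowhere else. Since $G$ is connected, we can change the parities at any even set of vertices. Every assignment violates an odd number of equations, and two choices of $\chi$ differ on an even set. This gives the first assertion.

In the second assertion, all equations outside $G'$ become satisfied. The remaining equations form a parity system on $G'$. Its right-hand sides have odd sum, because some assignment violates exactly one of them.

For the third assertion, first restrict to a subdivision of $H$. The equation of each subdividing vertex expresses one of its variables as a literal of the other. Substituting these literals one at a time gives $\mathrm{Ts}(H)$. $\square$

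### A.2 Proof of Lemma 2.5

In both constructions, we replace every vertex $v$ of degree $t$ by a connected subcubic gadget with $t$ *ports* of degree at most $2$. Each edge at $v$ is attached to its own port. One vertex of the gadget receives the value $\chi(v)$, and the others receive $0$. The equations of the gadget then add up to the equation of $v$.

**The graph $G_1$.** The gadget is a path on $t$ vertices. Since $G$ is a minor of $G_1$, we have $\mathrm{tw}(G_1)\ge\mathrm{tw}(G)$.

Let $C$ be a clause of the equation of $v$. Under the assignment falsifying $C$, the equations along the path force its edges one by one, and the last equation is violated. Resolving the $t$ clauses involved derives $C$, using $2t-1$ clauses in all.

If the derivation of the empty clause uses $C$, then each of its $t$ variables is resolved, so $t\le s$. The new refutation therefore has size at most $2s^2$.

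**The graph $G_2$.** The gadget is a cubic expander with $\Theta(t)$ vertices, in which $t$ edges are subdivided to create the ports. For some constant $0<\alpha_0\le1$, every cut of the gadget has at least $\alpha_0$ times as many edges as there are ports on the side with fewer ports.

By Lemma 2.1, $L(G)$ has a node-well-linked set $F\subseteq E(G)$ of size $\Omega(w)$. Give weight $1$ to one port of each edge of $F$, and weight $0$ to all other vertices.

Consider $S\subseteq V(G_2)$. Assign every gadget to a side of the cut that contains at least half of its ports. Call an edge of $G$ *bad* if it lies in $\mathrm{out}(S)$, or if one of its ports is not on the side assigned to that port's gadget. There are at most $d(S)/\alpha_0$ bad edges.

Two adjacent edges that are not bad have all their ports on the same side. So every path in $L(G)$ between edges of $F$ whose terminals lie on different sides contains a bad edge. There are $\min\{\pi(S),|F|-\pi(S)\}$ disjoint such paths. Hence the weighting is $\alpha_0$-well-linked.

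Finally, each clause $C$ of $\mathrm{Ts}(G)$ is implied by the clauses of one gadget, which involve $O(\Delta)$ variables. By completeness of resolution, $C$ or a subclause of it has a derivation of size $2^{O(\Delta)}$.

For SoS, write $M_C$ as the sum of the $2^{O(\Delta)}$ monomials that describe its extensions to all these variables. Each extension falsifies some clause $C'$ of the gadget, so its monomial is a multiple of $M_{C'}$. Substituting these sums into the refutation multiplies its size by $2^{O(\Delta)}$. $\square$
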